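\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Free boundary regularity for fractional optimal partitions]{Free boundary regularity for optimal partitions\\ driven by the fractional Laplacian}
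\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider partitions of a domain of $\R^N$ which minimize the sum of the first Dirichlet eigenvalues of $(-\Delta)^s$. For every $s\in(0,1)$ we prove that the free boundary has locally finite $(N-1)$-dimensional measure, and that it is a $C^{1,\alpha}$ hypersurface outside a closed set of dimension at most $N-2$. A regularity theory for such interfaces was available only for $s=1/2$. We also show that all vanishing orders lie in $\{s\}\cup[s+\delta,2s-\delta]$ and that at most $K$ cells meet at any point, with $\delta$ and $K$ depending only on $N$ and $s$. The same results hold for segregated minimizers of the Dirichlet energy, for which the dimension $N-2$ is attained.

The starting point is that the far field of each phase acts on it as a positive source. Locally the problem is therefore of torsional type, and the non-degeneracy argument of Fioravanti, Soave and Tortone for torsional partitions can be applied to it.
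\end{abstract}

\maketitle

\section{Introduction}

The interfaces of partitions minimizing a sum of first eigenvalues of the Laplacian are well understood: they are regular hypersurfaces, up to a singular set of codimension two. We refer to \cite{CL07,CL08,CTV,TT} and to the survey \cite{OV}. This paper deals with the nonlocal version of that theory. Throughout, $N\ge2$, $k\ge2$, $s\in(0,1)$ and $a:=1-2s$.

\smallskip

\textbf{Problem A: Optimal fractional partitions.} For a bounded smooth domain $\Omega\subset\R^N$, minimize $\sum_{i=1}^k\lambda_{1,s}(\omega_i)$ among disjoint subsets $\omega_i$ of $\Omega$, where $\lambda_{1,s}$ is the first Dirichlet eigenvalue of $(-\Delta)^s$. In terms of the eigenfunctions, the problem reads
\begin{equation}\label{pbA}
\min\left\{\sum_{i=1}^k[u_i]_{H^s(\R^N)}^2\ \left|\
\begin{array}{l}
u_i\in H^s(\R^N),\quad u_i\ge0,\quad u_i=0\text{ outside }\Omega,\\
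\|u_i\|_{L^2}=1,\quad u_iu_j=0\text{ a.e. for }i\ne j
\end{array}\right.\right\}.
\end{equation}

\textbf{Problem B: Segregated $s$-harmonic functions.} Let $\cB_1$ be the upper unit half-ball of $\R^{N+1}=\{(x,t)\}$. Let $\mathbf G=(G_1,\dots,G_k)$ be bounded, non-negative and of finite energy. Assume that $G_iG_j=0$ on $\{t=0\}$ for $i\ne j$, and that $\mathbf G\not\equiv0$ on the hemisphere. Study
\begin{equation}\label{pbB}
\min\left\{\sum_{i=1}^k\int_{\cB_1}t^a|\nabla U_i|^2\ \left|\
\begin{array}{l}
U_i=G_i\text{ on the hemisphere},\\
U_iU_j=0\text{ a.e. on }\{t=0\}\text{ for }i\ne j
\end{array}\right.\right\}.
\end{equation}
In this case we set $u_i:=U_i(\cdot,0)$, and $\Omega$ is the unit ball of $\R^N$.

\smallskip

Segregated configurations for the fractional Laplacian were obtained in \cite{TVZ1,TVZ2} as limits of strongly competing systems, and quasi-open optimal partitions were constructed in \cite{Ri}. Tortone and Zilio \cite{TZ} proved that Problem A has solutions, that the eigenfunctions of every optimal partition are of class $C^{0,s}$, and hence that the cells can be taken open. Much less is known about the interface. For $s=1/2$, De Silva and Terracini \cite{DST} proved partial regularity of the free boundary of segregated minimal configurations. The extension of their analysis to all $s\in(0,1)$ is proposed in the introduction of \cite{TZ} and, to our knowledge, has remained open. We settle this question for minimizers.

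The idea which drives the proof comes from a local problem. Fioravanti, Soave and Tortone \cite{FST} study partitions that are optimal for the torsional rigidity. They show that the densities cannot decay faster than $r^2$ at a nodal point: otherwise it would pay to erase all the phases in a small ball and to give one of them the torsion function of that ball. For the eigenvalues of the Laplacian there is no source term, and no such bound. Problems A and B have no constant source term either. However, the mass of a phase lying outside a ball acts inside the ball as a positive source. Once this far field is subtracted, the functional becomes a torsion energy, and the competitor of \cite{FST} is available.

\subsection{Main results}
Let $\bu=(u_1,\dots,u_k)$ come from a minimizer of \eqref{pbA} or \eqref{pbB}, and let $\omega_i:=\{u_i>0\}$. The nodal set, the free boundary and the set of phases present at a point are
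\[
Z(\bu):=\{\bu=0\}\cap\Omega,\qquad\Gamma(\bu):=\bigcup_i\pa\omega_i\cap\Omega,\qquad\cI(x_0):=\{i\ |\ x_0\in\overline{\omega_i}\}.
\]

\begin{definition}
The \emph{vanishing order} of $\bu$ at $x_0\in Z(\bu)$ is
\[
\cO(\bu,x_0):=\lim_{r\to0^+}\frac{\log\sup_{B_r(x_0)}|\bu|}{\log r}.
\]
\end{definition}

The existence of this limit is part of our first result, which is a strong unique continuation principle with universal constants.

\begin{theorem}\label{t:nondeg}
There exist $\delta,K>0$ depending only on $N$ and $s$, and $c>0$ depending only on $N$, $s$ and $k$, such that every minimizer of \eqref{pbA} or \eqref{pbB} has the following properties.
\begin{enumerate}
\item[($i$)] $\cO(\bu,x_0)\in[s,2s-\delta]$ for every $x_0\in Z(\bu)$. Moreover, $Z(\bu)=\Gamma(\bu)$.
\item[($ii$)] $2\le\#\cI(x_0)\le K$ for every $x_0\in Z(\bu)$.
\item[($iii$)] There is $r_0>0$ such that, if $r\le r_0$, $B_{2r}(x_0)\subset\Omega$ and $i\in\cI(x_0)$, then $B_r(x_0)$ contains a ball of radius $cr$ on which $u_i\ge c\sup_{B_r(x_0)}|\bu|$.
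\end{enumerate}
\end{theorem}

This should be compared with the case $s=1$. There, the $m$ nodal sectors of $|\operatorname{Re}z^{m/2}|$ give a local minimizer for every $m\ge2$, so that neither the order nor the number of phases is bounded. In the torsional problem of \cite{FST} the order is at most $2$, and profiles of the critical order $2$ have to be taken into account. Here the critical order is $2s$, and it is never reached. The reason is that the mass forced at one scale strengthens the source at all smaller scales.

Our main result describes the free boundary.

\begin{theorem}\label{t:fb}
Let $\bu$ come from a minimizer of \eqref{pbA} or \eqref{pbB}.
\begin{enumerate}
\item[($a$)] If $x_0\in Z(\bu)$, then either $\cO(\bu,x_0)=s$ or $\cO(\bu,x_0)\ge s+\delta$, with $\delta=\delta(N,s)>0$. The set $\Sigma(\bu):=\{x_0\in Z(\bu)\ |\ \cO(\bu,x_0)>s\}$ is closed in $\Omega$, and:
\begin{enumerate}
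\item[($i$)] $\cH^{N-1}(Z(\bu)\cap B_r(x_0))\le C(N,s,k)\,r^{N-1}$ whenever $r\le r_0$ and $B_{2r}(x_0)\subset\Omega$;
\item[($ii$)] $\dim_\cH\Sigma(\bu)\le N-2$, and $\Sigma(\bu)$ is locally finite if $N=2$.
\end{enumerate}
\item[($b$)] Near each $x_0\in Z(\bu)\setminus\Sigma(\bu)$, the set $Z(\bu)$ is a $C^{1,\alpha}$ hypersurface, for every $\alpha<\min\{1,2s\}$. It separates exactly two cells $\omega_i$ and $\omega_j$, and there are $b>0$ and a unit vector $e$ such that
\[
u_i(x_0+x)=b\,(x\cdot e)_+^s+o(|x|^s),\qquad u_j(x_0+x)=b\,(x\cdot e)_-^s+o(|x|^s).
\]
\end{enumerate}
\end{theorem}

As far as we know, the universal bounds in Theorem \ref{t:nondeg} and the measure estimate are new also for $s=1/2$. The bound on the singular set cannot be improved by any local argument.

\begin{proposition}\label{p:sharp}
For every $s\in(0,1)$ and $N\ge2$ there is a minimizer of \eqref{pbB}, with $k=3$, whose singular set has dimension $N-2$.
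\end{proposition}

Let us describe the proof and the origin of its ingredients. From \cite{FST} we take the torsion competitor, and also the way of removing the normalization so that minimality passes to blow-up limits. Two things are added here: the reduction to a torsion energy, and an estimate of the cost of the competitor which does not depend on $k$. A related phenomenon is known for a single phase. Positive $s$-harmonic functions in cones have degree less than $2s$ \cite{BB}, and in narrow cones they converge to torsion functions as $s\to1$ \cite{TTV}.

Non-degeneracy yields a clean-up lemma, in the sense of \cite{CKL}, which holds at singular points too. Blow-ups are then studied with the Almgren formula, as in \cite{CL08,TT,TZ}.

In the local case the difference of two adjacent densities solves an elliptic equation across the interface, and the regularity follows from the implicit function theorem. This fails for $s<1$. As in \cite{DST}, we use instead an improvement of flatness. The displacement functions and the barriers are modelled on those of the thin one-phase problem \cite{DSR,DSSS}. We observe that, for every $s$, the angular averages of the two linearized displacements glue into an ordinary harmonic function of $N$ variables. Together with the half-relaxed limits of Barles and Perthame \cite{BP}, this removes the need for a Harnack inequality at the free boundary.

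\subsection{Related problems}
All our results are interior ones, and concern minimizers. We do not treat general limits of competing systems, the higher regularity of the interface, or the rectifiability of $\Sigma(\bu)$. The example in Proposition \ref{p:sharp} is a solution to Problem B, and we do not exhibit a domain for which Problem A has a singular solution. It would also be interesting to know whether $K=3$ when $N=2$.

\subsection{Structure of the paper}
Section \ref{s:basic} introduces a scale-invariant class containing the solutions to both problems, and proves its compactness. Non-degeneracy and the clean-up lemma are established in Section \ref{s:nondeg}. Section \ref{s:blow} contains the blow-up analysis and the proof of Theorem \ref{t:nondeg}. The improvement of flatness occupies Section \ref{s:flat}. Theorem \ref{t:fb} and Proposition \ref{p:sharp} are proved in Sections \ref{s:reg} and \ref{s:ex}.

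\subsection{Notations}
We write $X=(x,t)$ and $x=(x',x_N)$, and identify $\R^N$ with $\{t=0\}$. Balls of $\R^N$ are denoted by $B_r(x_0)$. We set $\cB_r(x_0):=\{|X-x_0|<r,\ t\ge0\}$, and $S_r(x_0)$ is the curved part of its boundary. The center is omitted when it is $0$. The Sobolev space with weight $t^a$ is $H^1_a$, and $H^1_{a,0}(\cB_r)$ consists of the functions vanishing on $S_r$. Traces on $\{t=0\}$ are denoted by lower case letters. A vector $\bV$ is \emph{segregated} if $v_iv_j=0$ a.e. for $i\ne j$. We set
\[
L_a:=\Delta+\frac at\pa_t,\qquad E(W;A):=\int_At^a|\nabla W|^2,\qquad M_i(x,r):=\sup_{\cB_r(x)}U_i,\qquad M:=\max_iM_i.
\]
Equations involving $L_a$ are understood in $\{t>0\}$. The \emph{conormal derivative} of $W$ is $-\lim_{t\to0^+}t^a\pa_tW$. Unless otherwise stated, constants depend only on $N$, $s$ and $k$. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$ with $C=C(N,s)$.

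\section{Almost-minimality, Euler-Lagrange equations and compactness}\label{s:basic}

\subsection{Linear theory}
The Poisson extension $\mathcal P[u]$ is the convolution of $u$ with the probability kernel $c_{N,s}t^{2s}(|x|^2+t^2)^{-(N+2s)/2}$. It minimizes $E(\cdot\,;\R^{N+1}_+)$ among the functions with trace $u$, and its energy is a fixed multiple of $[u]^2_{H^s}$, see \cite{CS}. We shall use the following standard facts.

\smallskip

(L1) Let $W\ge0$ satisfy $\int t^a\nabla W\cdot\nabla\phi\le\lambda\int_{B_r}w\phi$ for all $0\le\phi\in H^1_{a,0}(\cB_r)$, with $\lambda r^{2s}\ge0$ small in terms of $N$ and $s$. Then $W$ satisfies the Caccioppoli inequality, and the local maximum principle with any exponent $p>0$. If $w=0$ on at least half of $B_{r/2}$, then $\sup_{\cB_{r/2}}W\le(1-c)\sup_{\cB_r}W$. Non-negative supersolutions with $\lambda=0$ satisfy the weak Harnack inequality.

For $\lambda=0$ this is the theory of \cite{FKS}, after even reflection. The decay of the supremum follows from the weak Harnack inequality for $\sup W-W$, whose $L^2$ norm is bounded from below by the Caccioppoli inequality and the compactness of the trace. For $\lambda>0$ one applies the same theory to $W/g$ and to the weight $t^ag^2$, where $g=1-\lambda t^{2s}/(2s)$.

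\smallskip

(L2) Let $h\in H^1_a$ solve $L_ah=0$. If its conormal derivative is bounded, then $h$ is H\"older continuous up to $\{t=0\}$. If its conormal derivative vanishes, then $h$ is smooth up to $\{t=0\}$. If its trace vanishes, then $h/t^{2s}$ is smooth up to $\{t=0\}$. In each case the corresponding local estimates hold. See \cite{CabS,STV}.

\smallskip

(L3) Let $h\in H^1_a$ solve $L_ah=0$. If $h\le m$ in $\cB_{3/4}$, with $m\ge0$, and $h$ has zero trace there, then $h\le Cmt^{2s}$ in $\cB_{1/2}$. If $h\ge0$ in $\cB_2$, then $h\ge c\,h(0,1)t^{2s}$ in $\cB_1$.

Indeed, $t^{2s}$ and $q:=|x-y|^2-\frac N{1+a}t^2$ are solutions. For the first bound, compare $h$ with $16m\big(q+(1+\frac N{1+a})t^{2s}\big)$ in $\cB_{1/4}(y)$. For the second, use the interior Harnack inequality, and compare $h$ with a multiple of $t^{2s}-q$ in $B_{1/4}(y)\times(0,t_0)$, with $t_0$ small.

\subsection{A scale-invariant class}
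A \emph{competitor} for $\bU$ in $\cB_r(x_0)$ is a segregated $\bV$ such that $V_i-U_i\in H^1_{a,0}(\cB_r(x_0))$ for all $i$.

\begin{definition}\label{d:class}
Let $\sigma\in[0,1/2]$, and let $\bU\in H^1_a(\cB_r(x_0);\R^k)$ be bounded, non-negative, segregated and not identically zero. We say that $\bU\in\cM_\sigma(\cB_r(x_0))$ if there are $\lambda_1,\dots,\lambda_k,\tau\ge0$ with
\[
\lambda_ir^{2s}\le\sigma,\qquad\tau|B_r|\,M(x_0,r)^2\le\sigma,
\]
such that every competitor $\bV$ satisfies
\begin{equation}\label{e:min}
\sum_{i=1}^k\frac{J_i(V_i)-J_i(U_i)}{1+\tau\int_{B_r(x_0)}(v_i^2-u_i^2)}\ge0,\qquad J_i(W):=E(W;\cB_r(x_0))-\lambda_i\int_{B_r(x_0)}w^2.
\end{equation}
An \emph{entire minimizer} is a function belonging to $\cM_0(\cB_r)$ for every $r>0$.
\end{definition}

The class is invariant under horizontal translations and rotations, dilations, and multiplication by positive constants. Since $N>2s$, if $\cB_\rho(y)\subset\cB_r(x_0)$ then
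\begin{equation}\label{e:restr}
\bU\in\cM_\sigma(\cB_r(x_0))\quad\Longrightarrow\quad\bU\in\cM_{\sigma(\rho/r)^{2s}}(\cB_\rho(y)).
\end{equation}
For this reason we state most estimates at unit scale. From now on $\sigma\le\sigma_0$, where $\sigma_0=\sigma_0(N,s,k)>0$ will be decreased finitely many times. The notation $\omega_i$, $Z$, $\cI$, $\cO$, $\Sigma$ extends to this class in the obvious way.

\begin{lemma}\label{l:belong}
Minimizers of \eqref{pbB} belong to $\cM_0(\cB_1)$. If $\bu$ minimizes \eqref{pbA} and $\bU=\mathcal P[\bu]$, then there is $r_0>0$ such that $\bU\in\cM_{\sigma_0}(\cB_r(x_0))$ whenever $r\le2r_0$ and $B_r(x_0)\subset\Omega$.
\end{lemma}

\begin{proof}
Minimizers of \eqref{pbB} are bounded and non-negative by truncation. Minimizers of \eqref{pbA} are bounded by \cite{TZ}. Take $\tau=1$ and $\lambda_i=E(U_i;\R^{N+1}_+)$. The size conditions hold for small $r$. Extend a competitor $\bV$ by $\bU$. The functions $|v_i|/\|v_i\|_{L^2}$ are admissible in \eqref{pbA}, and therefore
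\[
\sum_i\frac{E(V_i;\R^{N+1}_+)-\lambda_i\|v_i\|_{L^2}^2}{\|v_i\|_{L^2}^2}\ge0.
\]
Since $\|v_i\|_{L^2}^2=1+\int_{B_r(x_0)}(v_i^2-u_i^2)$, this is \eqref{e:min}.
\end{proof}

\begin{lemma}\label{l:EL}
Let $\bU\in\cM_\sigma(\cB_r)$. Every competitor $\bV$ satisfies
\begin{equation}\label{e:almost}
E(\bU;\cB_r)\le(1+4\sigma)E(\bV;\cB_r)+C\sigma r^{N-2s}M(0,r)^2.
\end{equation}
Moreover, if $\phi\in H^1_{a,0}(\cB_r)$ has zero trace a.e. on $\{u_i=0\}$, then
\begin{equation}\label{e:EL}
\int_{\cB_r}t^a\nabla U_i\cdot\nabla\phi=\lambda_i\int_{B_r}u_i\phi.
\end{equation}
The inequality $\le$ holds in \eqref{e:EL} for every $\phi\ge0$ in $H^1_{a,0}(\cB_r)$. In particular, $L_aU_i=0$ and (L1) applies to $U_i$.
\end{lemma}

\begin{proof}
For \eqref{e:almost} we may assume, by truncation, that $0\le V_i\le M(0,r)$. Then the denominators in \eqref{e:min} lie in $[1-\sigma,1+\sigma]$, and $\sum_i\lambda_i\int u_i^2\le C\sigma r^{N-2s}M(0,r)^2$. This gives \eqref{e:almost}.

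Replacing only $U_i$, by $U_i+\e\phi$, we obtain a competitor. Hence $J_i(U_i+\e\phi)\ge J_i(U_i)$ for all $\e\in\R$, which gives \eqref{e:EL}. For a smooth $\phi\ge0$, test \eqref{e:EL} with $\phi\min\{U_i/\e,1\}$, discard the non-negative term containing $|\nabla U_i|^2$, and let $\e\to0^+$.
\end{proof}

\subsection{Pointwise estimates}
The next lemma uses only that each component is a non-negative solution in $\{t>0\}$ and a subsolution up to $\{t=0\}$. The first bound is a Carleson estimate, in the spirit of \cite{CFMS}.

\begin{lemma}\label{l:point}
Let $\bU\in\cM_\sigma(\cB_2)$. Then, with constants independent of $k$,
\begin{gather}
M_i(0,R)\le C_RU_i(0,1)\quad\text{for }R<2,\qquad U_i\ge c\,M_i(0,1)\,t^{2s}\quad\text{in }\overline{\cB_1},\label{e:hopf}\\
\frac{M_i(0,\rho)}{\rho^{2s}}\asymp M_i(0,1)+\int_{B_1}\frac{u_i(y)}{(\rho+|y|)^{N+2s}}\,dy\qquad\text{for }0<\rho\le1.\label{e:tail}
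\end{gather}
\end{lemma}

\begin{proof}
Fix $R<R'<2$. Harnack chains give $U_i\le Ct^{-m}U_i(0,1)$ in $\cB_{R'}$, for some $m>0$. If $mp<1+a$, the $L^p(t^a)$ norm of $U_i$ in $\cB_{R'}$ is thus at most $CU_i(0,1)$. The local maximum principle gives the first bound in \eqref{e:hopf}, and (L3) gives the second. By scaling, $M_i(0,\rho)\asymp U_i(0,\rho)$.

Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{3/4}$, and split
\begin{equation}\label{e:split}
U_i=W_i+h_i,\qquad W_i:=\mathcal P[\chi u_i].
\end{equation}
Then $|h_i|\le M_i(0,1)$ in $\cB_1$, and $h_i$ has zero trace on $B_{3/4}$. By (L3), $|h_i(0,\rho)|\le C\rho^{2s}M_i(0,1)$. The upper bound in \eqref{e:tail} now follows from the form of the Poisson kernel. So does the lower bound, because $\rho^{2s}M_i(0,1)\le CU_i(0,\rho)$ by \eqref{e:hopf}.
\end{proof}

We need a modulus of continuity which is uniform in the class. Any exponent will do.

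\begin{lemma}\label{l:holder}
There is $\beta>0$ such that $\|\bU\|_{C^{0,\beta}(\cB_1)}\le CM(0,1)$ for all $\bU\in\cM_\sigma(\cB_2)$.
\end{lemma}

\begin{proof}
Let $M(0,1)=1$, so that $M(0,3/2)\le C$. Fix $x\in B_{5/4}$ and $r\le1/8$; all balls are centered at $x$. If $i\ne j$, at each dyadic scale one of $u_i$, $u_j$ vanishes on half of the ball. By (L1), $M_i(x,2r)M_j(x,2r)\le Cr^{2\beta}$ for some $\beta\in(0,s]$. Hence $M_j(x,2r)\le Cr^\beta$ for all $j$ except possibly one index $i$.

Let $\eta$ be a cut-off function which vanishes in $\cB_{r/2}$ and equals $1$ near $S_r$. Set $V_j:=\eta U_j$ for $j\ne i$. Let $V_i$ equal $U_i$ outside $\cB_{r/2}$ and minimize the energy in $\cB_{r/2}$, with no constraint on the trace. This defines a competitor. By the Caccioppoli inequality,
\[
E(U_i;\cB_r)\le Cr^{N-2s},\qquad E(U_j;\cB_r)+E(V_j;\cB_r)\le Cr^{N-2s+2\beta}\quad(j\ne i).
\]
Therefore \eqref{e:almost} and \eqref{e:restr} give
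\[
E(U_i-V_i;\cB_{r/2})=E(U_i;\cB_r)-E(V_i;\cB_r)\le Cr^{N-2s+2\beta}.
\]
By the gradient estimate for $V_i$ in (L2), for $\rho\le r$ we get
\[
E(\bU;\cB_\rho)\le C(\rho/r)^{N-2s+2}E(\bU;\cB_r)+Cr^{N-2s+2\beta}.
\]
The usual iteration yields $E(\bU;\cB_r)\le Cr^{N-2s+2\beta}$. We conclude by the Poincar\'e inequality, Campanato's criterion and the interior estimates in $\{t>0\}$.
\end{proof}

\begin{lemma}\label{l:comp}
Let $\bU_n\in\cM_{\sigma_n}(\cB_{R_n})$, with $\sigma_n\to0$ and $2\le R_n\to R\in[2,\infty]$, be normalized by $M(0,1)=1$. A subsequence converges, locally uniformly in $\cB_R$ and locally strongly in $H^1_a$, to a function $\bU$ which belongs to $\cM_0(\cB_r)$ for all $r<R$.
\end{lemma}

\begin{proof}
By \eqref{e:hopf}, the interior Harnack inequality, Lemma \ref{l:holder} and the Caccioppoli inequality, a subsequence converges locally uniformly and weakly. The limit is segregated, non-negative and not identically zero in any half-ball.

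Fix $r<r'<R$ and a cut-off function $0\le\phi\le1$, compactly supported in $\cB_{r'}$ and equal to $1$ in $\cB_r$. Let $\delta_n:=\sup_{\cB_{r'}}|\bU_n-\bU|$. Testing the subsolution inequality with $\phi(U_{n,i}-U_i+\delta_n)\ge0$, we find
\[
\limsup_n\int t^a\phi\,\nabla U_{n,i}\cdot\nabla(U_{n,i}-U_i)\le0.
\]
Hence the convergence is locally strong.

Let $\bV\ge0$ be a competitor for $\bU$ in $\cB_r$, extended by $\bU$, and set
\[
V_{n,i}:=\phi\,(V_i-\delta_n)_++(1-\phi)U_{n,i}.
\]
In $\cB_{r'}\setminus\cB_r$ we have $0\le V_{n,i}\le U_{n,i}$. Thus $\bV_n$ is segregated, and it is a competitor for $\bU_n$ in $\cB_{r'}$. Since $\bV_n\to\bV$ strongly, \eqref{e:almost} gives $E(\bU;\cB_r)\le E(\bV;\cB_r)$.
\end{proof}

\section{Non-degeneracy and unique continuation}\label{s:nondeg}

By \eqref{e:hopf}, the extension cannot vanish faster than $r^{2s}$. This says nothing yet about the trace, as the function $t^{2s}$ shows. The next proposition transfers the information to the trace. Its proof follows the scheme of the non-degeneracy theorem in \cite[Section 3]{FST}.

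\begin{proposition}\label{p:torsion}
There is $c_0=c_0(N,s)>0$ such that $\sup_{B_1}|\bu|\ge c_0M(0,1)$ for every $\bU\in\cM_0(\cB_2)$.
\end{proposition}

\begin{proof}
All the constants in this proof are independent of $k$. We may assume that $M(0,1)=M_1(0,1)=1$ and that $\e:=\sup_{B_1}|\bu|$ is small.

\emph{Step 1) The torsional structure.} Split $U_j=W_j+h_j$ as in \eqref{e:split}. By segregation $\sum_ju_j\le\e$ in $B_1$, and hence $\sum_jW_j\le\e$. Let $f_j:=\lim_{t\to0^+}t^a\pa_th_j$. By (L2) and (L3), $|f_j|\le C$ in $B_{1/2}$, and
\begin{equation}\label{e:source}
\int t^a\nabla h_j\cdot\nabla\phi=-\int_{B_{1/2}}f_j\phi\qquad\text{for all }\phi\in H^1_{a,0}(\cB_{1/2}).
\end{equation}
In other words, $(W_j)$ is a segregated minimizer in $\cB_{1/2}$ of the torsion energy $\sum_j\big(E(W_j)-2\int f_jw_j\big)$.

The source of the first phase is positive. Indeed, $U_1\ge c_1t^{2s}$ in $\cB_1$ by \eqref{e:hopf}, so that $c_1t^{2s}-h_1\le\e$. By (L3), $h_1\ge(c_1-C\e)t^{2s}$ in $\cB_{1/2}$. For small $\e$ it follows that
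\[
f_1\ge\kappa:=sc_1\qquad\text{in }B_{1/2}.
\]

\emph{Step 2) The cost of erasing the phases.} Let $\eta$ be a cut-off function supported in $\cB_{1/2}$ and equal to $1$ in $\cB_{1/4}$. The traces of $\eta W_j$ and $\eta^2W_j$ vanish where $u_j$ does, so both functions are admissible in \eqref{e:EL}. The first one gives
\[
E(U_j-\eta W_j)=E(U_j)+E(\eta W_j),
\]
where energies are computed in $\cB_1$. The second one, with \eqref{e:source}, gives
\[
\sum_jE(\eta W_j)=\sum_j\int t^a|\nabla\eta|^2W_j^2+\sum_j\int_{B_{1/2}}f_j\eta^2u_j\le C\e^2+C\e.
\]

\emph{Step 3) Inserting a torsion function.} Let $\Phi\in H^1_{a,0}(\cB_{1/4})$ solve $L_a\Phi=0$ with conormal derivative $1$ on $B_{1/4}$. Then $\Phi\ge0$ and $T:=E(\Phi)=\int_{B_{1/4}}\Phi>0$. Set
\[
V_1:=U_1-\eta W_1+\kappa\Phi,\qquad V_j:=U_j-\eta W_j\quad(j\ge2).
\]
The trace of $U_j-\eta W_j$ is $(1-\eta)u_j$, which vanishes in $B_{1/4}$. Hence $\bV$ is a competitor. Since $U_1-\eta W_1=h_1$ in $\cB_{1/4}$, minimality and \eqref{e:source} give
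\[
0\le E(\bV)-E(\bU)=\sum_jE(\eta W_j)+\kappa^2T-2\kappa\int_{B_{1/4}}f_1\Phi\le C\e-\kappa^2T.
\]
This bounds $\e$ from below.
\end{proof}

\begin{corollary}\label{c:log}
Let $\bU\in\cM_\sigma(\cB_2)$. Then $B_1$ contains a ball of radius $c$ on which $|\bu|\ge cM(0,1)$. The set $Z(\bu)$ has zero Lebesgue measure, and $\#\cI(x_0)\ge2$ for all $x_0\in Z(\bu)$. Moreover,
\begin{equation}\label{e:log}
M(0,\theta)\ge c\,\theta^{2s}|\log\theta|\,M(0,1)\qquad\text{for }0<\theta\le1/2.
\end{equation}
\end{corollary}

\begin{proof}
If the first claim failed for all choices of $\sigma_0$ and $c$, Lemma \ref{l:comp} would give an element of $\cM_0(\cB_1)$ with zero trace. This contradicts Proposition \ref{p:torsion}. By scaling, $Z(\bu)$ has no density points, so it is negligible and $\cI(x_0)\ne\emptyset$ for all $x_0$.

Suppose that $\cI(x_0)=\{i\}$. In a small half-ball centered at $x_0$, every variation of $U_i$ gives a competitor. Hence \eqref{e:EL} holds there for all $\phi$, and $U_i$ is a non-trivial non-negative supersolution. By the weak Harnack inequality, $u_i(x_0)>0$.

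Finally, let $\rho=2^{-m}\in[\theta,1]$ and $|y|=3\rho/4$. By the first claim in $B_{\rho/4}(y)$ and by \eqref{e:hopf},
\[
\int_{B_\rho\setminus B_{\rho/2}}|\bu|\ge c\rho^NM(y,\rho/4)\ge c\rho^{N+2s}M(0,1).
\]
Thus each of these annuli contributes at least $cM(0,1)$ to the sum over $i$ of the integrals in \eqref{e:tail}, taken at radius $\theta$. This proves \eqref{e:log}.
\end{proof}

The logarithm in \eqref{e:log} allows the large phases to expel the small ones.

\begin{proposition}[Clean-up]\label{p:clean}
There is $\e_0>0$ such that, if $\bU\in\cM_\sigma(\cB_2)$ and $j\in\cI(0)$, then $M_j(0,1)\ge\e_0M(0,1)$. Moreover, $B_1$ contains a ball of radius $c$ on which $u_j\ge cM(0,1)$.
\end{proposition}

\begin{proof}
Suppose that $M_j(0,1)\le\e_0M(0,1)$, with $\e_0<1$. By segregation, $\omega_j\cap B_1$ is contained in $A:=\{|\bu|\le\e_0M(0,1)\}\cap B_1$. By \eqref{e:tail} and \eqref{e:log},
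\[
\frac{M_j(0,\theta)}{M(0,\theta)}\le\frac{C_1\big(1+\theta^{-N-2s}|A|\big)}{|\log\theta|}\,\frac{M_j(0,1)}{M(0,1)}.
\]
Fix $\theta\le1/2$ with $|\log\theta|\ge2C_1$. If $\e_0$ and $\sigma_0$ are small, then $|A|\le\theta^{N+2s}$. Otherwise Lemma \ref{l:comp} would give a minimizer whose nodal set has positive measure, against Corollary \ref{c:log}. Hence $M_j(0,\theta)\le\e_0M(0,\theta)$.

By \eqref{e:restr} the argument can be iterated. In the limit $u_j(0)\le\e_0|\bu(0)|$, which by segregation means that $u_j(0)=0$. Therefore $M_j(y,r)>\e_0M(y,r)$ whenever $y\in\omega_j$ and $\cB_{2r}(y)\subset\cB_2$. Letting $y\to0$ and $r\to1$ proves the first claim.

If the second claim failed, Lemma \ref{l:comp} would give a minimizer with $u_j=0$ in $B_1$ and $M_j(0,\rho)\ge\e_0M(0,\rho)$ for all $\rho\le1$. By (L3), $M_j(0,\rho)\le C\rho^{2s}$. This contradicts \eqref{e:log}.
\end{proof}

\section{Monotonicity formula and blow-up analysis}\label{s:blow}

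\subsection{The frequency function}
For $\bU$ as in Definition \ref{d:class}, let
\[
H(x,r):=\int_{S_r(x)}t^a|\bU|^2,\qquad D(x,r):=E(\bU;\cB_r(x))-\sum_i\lambda_i\int_{B_r(x)}u_i^2,\qquad\cN:=\frac{rD}H.
\]
The following formula is essentially contained in \cite[Section 2]{TZ}. In our class its proof is short.

\begin{lemma}\label{l:alm}
If $\bU\in\cM_\sigma(\cB_2)$, then $\cN(0,r)+C\sigma r^{2s}$ is non-negative and non-decreasing in $(0,1)$. If $\sigma=0$ and $\cN(0,\cdot)\equiv\gamma$, then $\bU$ is $\gamma$-homogeneous in $\cB_1$.
\end{lemma}

\begin{proof}
Testing \eqref{e:EL} with radial multiples of $U_i$ gives $D=\int_{S_r}t^a\bU\cdot\pa_\nu\bU$ for a.e. $r$. Hence $rH'=(N+1-2s)H+2rD$.

Next use in \eqref{e:min} the competitors $\bU(X+\e\psi(|X|)X)$, with $\psi$ a cut-off function. The numerators are $O(\e)$ and the denominators are $1+O(\e)$. Thus $\sum_iJ_i$ is stationary under these variations. Letting $\psi$ tend to the characteristic function of $[0,r]$, we obtain for a.e. $r$
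\[
rD'=(N-2s)D+2r\int_{S_r}t^a|\pa_\nu\bU|^2-2s\sum_i\lambda_i\int_{B_r}u_i^2.
\]
Therefore
\[
\cN'=\frac{2r}{H^2}\left(H\int_{S_r}t^a|\pa_\nu\bU|^2-D^2\right)-\frac{2s}H\sum_i\lambda_i\int_{B_r}u_i^2.
\]
The bracket is non-negative by the Cauchy-Schwarz inequality. By \eqref{e:hopf}, $H\ge cr^{N+1-2s}M(0,r)^2$, so that $H^{-1}\sum_i\lambda_i\int_{B_r}u_i^2\le C\sigma r^{2s-1}$. This proves the first claim. The second is the equality case in the Cauchy-Schwarz inequality.
\end{proof}

We call \emph{minimizing cone} an entire minimizer which is homogeneous of positive degree.

\begin{proposition}\label{p:blow}
Let $\bU\in\cM_\sigma(\cB_2)$, $x_0\in Z(\bu)$ and $r_n\to0^+$. A subsequence of $\bU(x_0+r_n\,\cdot)/M(x_0,r_n)$ converges to a minimizing cone $\bU_0$ of degree $\cN(x_0,0^+)$, with $U_{0,j}\not\equiv0$ for every $j\in\cI(x_0)$. Moreover, $\cO(\bu,x_0)=\cN(x_0,0^+)$.
\end{proposition}

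\begin{proof}
By \eqref{e:restr} and Lemma \ref{l:comp}, a subsequence converges to an entire minimizer $\bU_0$ with $\bU_0(0)=0$. By strong convergence its frequency is constant, equal to $\gamma:=\cN(x_0,0^+)$. Hence $\bU_0$ is $\gamma$-homogeneous and $\gamma>0$. The components with $j\in\cI(x_0)$ are non-trivial by Proposition \ref{p:clean}.

Since the sequence was arbitrary, $M(x_0,r/2)/M(x_0,r)\to2^{-\gamma}$, and so $\log M(x_0,r)/\log r\to\gamma$. By Corollary \ref{c:log}, $M(x_0,r)$ is comparable to $\sup_{B_r(x_0)}|\bu|$.
\end{proof}

\subsection{Universal bounds for minimizing cones}

\begin{lemma}\label{l:upper}
There are $\delta,K>0$, depending only on $N$ and $s$, such that every minimizing cone has degree $\gamma\le2s-\delta$ and at most $K$ non-trivial components. Each of them has a non-trivial trace.
\end{lemma}

\begin{proof}
Let $M(0,1)=1$. We compute $\int_{\cB_1}t^a\nabla U_i\cdot\nabla t^{2s}$ in two ways. Since $L_aU_i=0$ and $t^{2s}$ has zero trace, it equals $\gamma\int_{S_1}tU_i$. It also equals $2s\int_{\cB_1}\pa_tU_i$. Hence
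\begin{equation}\label{e:green}
(2s-\gamma)\int_{S_1}tU_i=2s\int_{B_1}u_i,\qquad\text{where}\quad\int_{S_1}tU_i\asymp M_i(0,1)
\end{equation}
by \eqref{e:hopf}. In particular $\gamma\le2s$.

By Proposition \ref{p:torsion}, $u_i(y)\ge c_0$ for some $i$ and some $y\in\overline{B_1}$. By \eqref{e:tail}, centered at $y$, and by homogeneity,
\[
c_0\le M_i(y,\rho)\le C\rho^{2s}+C\rho^{-N}\int_{B_1}u_i.
\]
Choosing $\rho$ small, we get $\int_{B_1}u_i\ge c(N,s)$. By \eqref{e:green}, $2s-\gamma\ge\delta(N,s)$.

If $U_j\not\equiv0$, then \eqref{e:green} now gives
\[
M_j(0,1)\,|\omega_j\cap B_1|\ge\int_{B_1}u_j\ge c(N,s)\,\delta\,M_j(0,1).
\]
The sets $\omega_j$ are disjoint, and the bound on their number follows.
\end{proof}

\subsection{Cones of least degree}
For $\xi\in\R$ and $t\ge0$, write $(\xi,t)=\varrho(\cos\vartheta,\sin\vartheta)$ and set
\[
P(\xi,t):=\left(\frac{\varrho+\xi}2\right)^s=\varrho^s\Theta(\vartheta),\qquad\Theta(\vartheta):=\cos^{2s}(\vartheta/2).
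\]
The trace of $P$ is $\xi_+^s$, and its conormal derivative vanishes for $\xi>0$. Near $\{\xi<0,\ t=0\}$, the function $P/t^{2s}=(2(\varrho-\xi))^{-s}$ is smooth and positive. Direct computations give
\begin{equation}\label{e:P}
L_aP=0,\qquad\pa_\xi P=\frac{sP}\varrho,\qquad\pa_tP\ge0,\qquad L_a(\varrho P)=\frac{2P}\varrho,\qquad L_a(\xi P)=\frac{2sP}\varrho.
\end{equation}
With $\xi=x_N$ we have
\begin{equation}\label{e:polar}
L_a=\Delta_{x'}+\pa_{\varrho\varrho}+\frac{1+a}\varrho\pa_\varrho-\frac{\mathcal A}{\varrho^2},\qquad\mathcal A:=-\frac1{\sin^a\vartheta}\pa_\vartheta(\sin^a\vartheta\,\pa_\vartheta).
\end{equation}
We impose on $\mathcal A$ the conormal condition at $\vartheta=0$ and the Dirichlet condition at $\vartheta=\pi$. Since $|a|<1$, this is a regular Sturm-Liouville problem. By \eqref{e:P}, both $\Theta$ and $(\cos\vartheta-s)\Theta$ are eigenfunctions. They have no zero and one zero in $(0,\pi)$, respectively. Hence the first two eigenvalues are
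\begin{equation}\label{e:eig}
s(1-s)\qquad\text{and}\qquad s(1-s)+2.
\end{equation}

A \emph{two-plane solution} is a function of the form $b\,(P(x\cdot e,t),P(-x\cdot e,t),0,\dots,0)$, up to relabelling, with $b>0$ and $|e|=1$. For a minimizing cone $\bU$, let $Y(\bU)\subset\R^N$ be the subspace of the directions along which $\bU$ is invariant. Since $Y(\bU)\subset Z(\bu)$, we have $\dim Y(\bU)\le N-1$.

\begin{lemma}\label{l:lower}
Let $\bU$ be a minimizing cone of degree $\gamma$. If $\dim Y(\bU)=N-1$, then $\bU$ is a two-plane solution. Otherwise $\gamma>s$.
\end{lemma}

\begin{proof}
Let $Y(\bU)=\{x_N=0\}$. Since $\#\cI(0)\ge2$, we may assume that $\omega_1=\{x_N>0\}$ and $\omega_2=\{x_N<0\}$. The other components vanish by Lemma \ref{l:upper}. The angular part of $U_1$ is a positive eigenfunction of $\mathcal A$, with eigenvalue $\gamma(\gamma+a)$. Hence $\gamma=s$ and $U_1=b_1P(x_N,t)$. In the same way, $U_2=b_2P(-x_N,t)$.

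The inner variation in the direction $\psi e_N$, with $\psi\in C_c^\infty(\R^{N+1})$, gives
\[
\sum_{i=1,2}\int F[U_i]\cdot\nabla\psi=0,\qquad F[W]:=t^a\big(|\nabla W|^2e_N-2\pa_NW\,\nabla W\big).
\]
Away from $\{\varrho=0\}$, the field $F[P]$ is divergence free and has no flux through $\{t=0\}$. Moreover $\pa_NP=\pa_\varrho P=sP/\varrho$ and $|\nabla P|^2=2s^2P^2\varrho^{-2}/(1+\cos\vartheta)$. It follows that the radial component of $F[P]$ is $-t^a|\nabla P|^2$, which is homogeneous of degree $-1$. Thus $\int F[P]\cdot\nabla\psi=\kappa\int_{\{\varrho=0\}}\psi$ for some $\kappa>0$. For $P(-x_N,t)$ the sign is reversed. Therefore $b_1=b_2$.

We now argue by downward induction on $\dim Y(\bU)\le N-2$. The set $\R^N\setminus Y(\bU)$ is connected and meets two different cells. Hence it contains a point $y\in Z(\bu)$. A blow-up at $y$ is invariant along $Y(\bU)$ and along $y$, so that $\cN(y,0^+)\ge s$ by induction. On the other hand, $\cN(y,R)=\cN(y/R,1)\to\gamma$ as $R\to\infty$, and so $\cN(y,0^+)\le\gamma$. In case of equality, $\bU$ would be $\gamma$-homogeneous also with respect to $y$, which forces $y\in Y(\bU)$. Therefore $\gamma>s$.
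\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nondeg}]
By Lemma \ref{l:belong}, the previous results apply in $\cB_{2r}(x_0)$ whenever $r\le r_0$ and $B_{2r}(x_0)\subset\Omega$. The bounds on $\cO(\bu,x_0)$ and the upper bound on $\#\cI(x_0)$ follow from Proposition \ref{p:blow} and Lemmas \ref{l:upper} and \ref{l:lower}. Corollary \ref{c:log} gives $\#\cI(x_0)\ge2$, and hence $Z(\bu)\subset\Gamma(\bu)$. The opposite inclusion holds because the cells are open and disjoint. Point ($iii$) is Proposition \ref{p:clean}.
\end{proof}

The free boundary condition will be used in the following form.

\begin{corollary}\label{c:visc}
Let $\bU\in\cM_\sigma(\cB_2)$, and let $x_0\in Z(\bu)$ satisfy $\liminf_{r\to0^+}r^{-s}M(x_0,r)>0$. Then $\cI(x_0)$ consists of two indices $i,j$, and $M_i(x_0,r)/M_j(x_0,r)\to1$ as $r\to0^+$.
\end{corollary}

\begin{proof}
The assumption gives $\cO(\bu,x_0)\le s$. By Lemma \ref{l:lower}, every blow-up at $x_0$ is a two-plane solution. By Proposition \ref{p:blow} and Corollary \ref{c:log}, its two non-trivial components are those in $\cI(x_0)$. They have the same supremum in $\cB_1$.
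\end{proof}

\section{Improvement of flatness}\label{s:flat}

In this section two of the components are denoted by $U_+$ and $U_-$. We write $P_\pm:=P(\pm x_N,t)$, $\varrho:=(x_N^2+t^2)^{1/2}$ and $\Pi:=\{\varrho=0\}$.

For $t>0$, the map $\xi\mapsto P(\xi,t)$ is an increasing bijection of $\R$ onto $(0,\infty)$, with logarithmic derivative $s(\xi^2+t^2)^{-1/2}$. Hence multiplications can be turned into translations: for small $|\kappa|$,
\begin{equation}\label{e:shift}
(1+\kappa)P(\xi,t)=P(\xi+w,t),\qquad w=(\xi^2+t^2)^{1/2}\Big(\frac\kappa s+O(\kappa^2)\Big),
\end{equation}
uniformly in $\xi$ and $t$.

\begin{definition}
We say that $\bU$ is \emph{$\e$-flat in $\cB_r(x_0)$}, with direction $e\in\pa B_1$ and coefficient $b>0$, if all the traces other than $u_\pm$ vanish in $B_r(x_0)$, and
\[
P(\pm(x-x_0)\cdot e-\e r,t)\le\frac{U_\pm(x,t)}b\le P(\pm(x-x_0)\cdot e+\e r,t)\qquad\text{in }\cB_r(x_0).
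\]
\end{definition}

\begin{lemma}\label{l:start}
For every $\e\in(0,1)$ there is $\zeta>0$ with the following property. If $\bU\in\cM_\sigma(\cB_4)$ and $|\bU-(P_+,P_-,0,\dots,0)|\le\zeta$ in $\cB_4$, then $\bU$ is $\e$-flat in $\cB_1$, with direction $e_N$ and coefficient $1$.
\end{lemma}

\begin{proof}
For small $\zeta$, the other traces vanish in $B_1$ by Proposition \ref{p:clean}. We treat $U_+$. We choose first $\eta\le\e/2$ small in terms of $\e$, and then $\zeta$ small in terms of $\eta$.

On $\{x_N\le-\eta/2\}$ we have $u_->0$, and hence $u_+=0$. Applying (L3) to $\pm(U_+-P_+)$ near that set, we get $|U_+-P_+|\le C_\eta\zeta P_+$ in $\cB_1\cap\{\varrho\ge\eta\}$. By \eqref{e:shift}, the required inequalities hold in this region.

In $\cB_1\cap\{\varrho<\eta\}$ we have $U_+\le2\eta^s\le(\e-\eta)^s\le P(x_N+\e,t)$. Moreover, \eqref{e:hopf} in $\cB_\eta((x',0))$ gives
\[
U_+\ge c\eta^{-s}t^{2s}\ge\e^{-s}t^{2s}\ge P(x_N-\e,t).\qedhere
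\]
\end{proof}

\begin{proposition}\label{p:improve}
For every $\alpha\in(0,1)$ there are $\rho,\e_1\in(0,1/2)$ and $C>0$ with the following property. Let $\bU\in\cM_\sigma(\cB_1)$ be $\e$-flat in $\cB_1$, with direction $e$ and coefficient $b$. Assume that $\bu(0)=0$, $\e\le\e_1$ and $\sigma\le\e_1\e$. Then $\bU$ is $\rho^\alpha\e$-flat in $\cB_\rho$, with a direction $e'$ and a coefficient $b'$ such that $|e'-e|+|b'/b-1|\le C\e$.
\end{proposition}

\begin{proof}
We may take $e=e_N$ and $b=1$. The constants $\rho$ and $C$ will be fixed in Step 5. It is enough to consider a sequence of configurations with $\e_n\to0$ and $\sigma_n/\e_n\to0$, and to prove the conclusion along a subsequence. We omit the index $n$ from $\e$, $U_\pm$ and $\lambda_\pm$.

\smallskip

\emph{Step 1) Convergence away from $\Pi$.} In $\cB_1\cap\{t>0\}$ define the displacements $h_{n,\pm}$ by
\[
U_\pm=P\big(\pm(x_N+\e h_{n,\pm}),t\big).
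\]
By flatness, $|h_{n,\pm}|\le1$. By \eqref{e:P}, where $\varrho\ge2\e$,
\[
\phi_{n,\pm}:=\frac{U_\pm-P_\pm}\e=\frac{sP_\pm}\varrho\big(\pm h_{n,\pm}+O(\e/\varrho)\big).
\]
We have $L_a\phi_{n,\pm}=0$. On $\{\pm x_N<-\e\}$ the trace of $\phi_{n,\pm}$ vanishes. On $\{\pm x_N>\e\}$ its conormal derivative is $\lambda_\pm u_\pm/\e$, which tends to $0$ uniformly. By (L2), along a subsequence, $\phi_{n,\pm}/P_\pm$ converges locally uniformly in $\cB_1\setminus\Pi$. Hence $h_{n,\pm}\to h_\pm$ in the same sense, with $h_\pm$ continuous in $\cB_1\setminus\Pi$. The functions $h_\pm P_\pm/\varrho$ solve the limit mixed problem, with zero data.

\smallskip

\emph{Step 2) Separation of variables.} We treat the sign $+$. Let $\bar h_+(x',\varrho)$ be the average of $h_+$ in $\vartheta$ with respect to the measure $\Theta^2\sin^a\vartheta\,d\vartheta$. Then
\[
\frac{h_+P_+}\varrho=\varrho^{s-1}\bar h_+\Theta+\phi^\perp,
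\]
with $\phi^\perp$ orthogonal to $\Theta$ in $L^2(\sin^a\vartheta\,d\vartheta)$. Each of the two terms solves the mixed problem. For any function $G(x',\varrho)$,
\[
\Big(\Delta_{x'}+\pa_{\varrho\varrho}+\frac{1+a}\varrho\pa_\varrho-\frac{s(1-s)}{\varrho^2}\Big)(\varrho^{s-1}G)=\varrho^{s-1}(\Delta_{x'}+\pa_{\varrho\varrho})G.
\]
By \eqref{e:polar} and \eqref{e:eig}, $\bar h_+$ is therefore harmonic in $(x',\varrho)$. For the same reason, the bounded function $G:=\varrho^{1-s}\|\phi^\perp\|_{L^2(\sin^a\vartheta\,d\vartheta)}$ satisfies $(\Delta_{x'}+\pa_{\varrho\varrho})G\ge2G/\varrho^2$ where it is positive. Thus $\widetilde G:=G/\varrho^2$ satisfies there
\[
\Big(\Delta_{x'}+\pa_{\varrho\varrho}+\frac4\varrho\pa_\varrho\Big)\widetilde G\ge0.
\]
Set $\varrho=|z|$ with $z\in\R^5$. Then $\widetilde G$ is subharmonic in the unit ball of $\R^{N-1}\times\R^5$ away from $\{z=0\}$, and $\widetilde G\le C|z|^{-2}$. For $\eta>0$, the function $(\widetilde G-\eta|z|^{-3})_+$ vanishes near $\{z=0\}$, so it is subharmonic in the whole ball. Since $|z|^{-2}$ is integrable, the mean value inequality bounds it locally, uniformly in $\eta$. Hence $G\le C\varrho^2$ locally.

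The estimates in (L2), applied at scale $\varrho$, turn this into $|\phi^\perp|\le C\varrho P_+$. The sign $-$ is treated by reflection. Define on $B_1\setminus\{y=0\}\subset\R^{N-1}\times\R$
\[
v(x',y):=\bar h_\pm(x',|y|)\qquad\text{for }\pm y>0.
\]
Then $|v|\le1$, $v$ is harmonic for $y\ne0$, and for every $R<1$
\begin{equation}\label{e:modes}
|h_\pm(X)-v(x',\pm\varrho)|\le C_R\,\varrho^2\qquad\text{in }\cB_R\setminus\Pi,
\end{equation}
with $C_R$ depending only on $N$, $s$ and $R$.

\smallskip

\emph{Step 3) The transmission condition.} Let $h_\pm^*(X):=\limsup_{n\to\infty,\,X'\to X}h_{n,\pm}(X')$, and define $h_{\pm*}$ with the lower limit. Both coincide with $h_\pm$ outside $\Pi$. Extend $v$ to $\{y=0\}$ in two ways:
\[
v^*(x',0):=\max_\pm h_\pm^*(x',0,0),\qquad v_*(x',0):=\min_\pm h_{\pm*}(x',0,0).
\]
Then $v^*$ is upper semi-continuous in $B_1$, and $v_*$ is lower semi-continuous. We claim that $v^*$ cannot be touched from above at a point $x_0=(x_0',0)$ by a function
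\begin{equation}\label{e:test}
\psi(x')+p_+y_++p_-y_-,\qquad\psi\text{ a quadratic polynomial},\quad p_++p_-<0.
\end{equation}

Suppose that it can. Add $|x'-x_0'|^2$ to $\psi$, and increase $p_\pm$ slightly, keeping $p_++p_-<0$. Choose $A>0$ with $\Delta\psi-2A\le-1$, and let
\[
g_\pm:=\psi(x')+p_\pm\varrho-A\varrho^2.
\]
By \eqref{e:modes}, for a small $r>0$ we have $h_\pm^*<g_\pm$ on the closed hemisphere $S_r(x_0)$. By compactness there is $\kappa>0$ such that, for large $n$,
\begin{equation}\label{e:margin}
h_{n,\pm}\le g_\pm-3\kappa\qquad\text{on }S_r(x_0)\cap\{t>0\}.
\end{equation}

\emph{The barriers.} Fix $T>0$ with $T+\psi>1$ in $B_1$. For $\mu\in[-2\kappa,T]$, let $d=d_\mu$ be the signed distance in $\R^N$ from the surface $\{x_N+\e(\psi(x')+\mu)=0\}$, positive above it. For large $n$ it is smooth in $B_1$, and $d=x_N+\e(\psi+\mu)+O(\e^2)$ in $C^2(B_1)$. Let $\varrho_d:=(d^2+t^2)^{1/2}$, and set
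\begin{align*}
V_+^\mu&:=\Big(1+\e s(p_+-A\varrho_d)-\frac{\lambda_+}st^{2s}\Big)P(d,t),\\
V_-^\mu&:=\big(1-\e s(p_--A\varrho_d)\big)P(-d,t).
\end{align*}
By \eqref{e:shift}, and since $\lambda_+=o(\e)$, we have
\begin{equation}\label{e:disp}
V_\pm^\mu=P\big(\pm(x_N+\e(g_\pm+\mu+o(1))),t\big)
\end{equation}
uniformly in $\cB_1\cap\{t>0\}$ and in $\mu$. Since $|\nabla d|=1$, \eqref{e:P} gives, for $P=P(\pm d,t)$,
\[
L_aP=\pm\frac{sP}{\varrho_d}\Delta d,\qquad L_a(\varrho_dP)=\frac{2P}{\varrho_d}+O(\e)P,\qquad L_a(t^{2s}P)=4st^{2s-1}\pa_tP+t^{2s}L_aP\ge-\frac{C\e P}{\varrho_d}.
\]
Therefore, for large $n$,
\[
\pm L_aV_\pm^\mu\le\frac{\e sP(\pm d,t)}{\varrho_d}\big(\Delta\psi-2A+o(1)\big)<0.
\]
On $\{d>0\}$, the conormal derivative of $V_+^\mu$ is $2\lambda_+P\ge\lambda_+V_+^\mu$. On $\{d<0\}$, that of $V_-^\mu$ is zero. By \eqref{e:margin} and \eqref{e:disp}, the inequalities
\begin{equation}\label{e:order}
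U_+\le V_+^\mu,\qquad U_-\ge V_-^\mu
\end{equation}
hold on the closed hemisphere $S_r(x_0)$ for all $\mu\in[-2\kappa,T]$.

\emph{Sliding.} Fix a large $n$. Let $I$ be the set of $\mu\in[-\kappa,T]$ such that $u_->0$ on the compact set $\overline{B_r(x_0)}\cap\{d_\mu\le0\}$. It is relatively open, and $T\in I$ by flatness.

If $\mu\in I$, then \eqref{e:order} holds in all of $\cB_r(x_0)$. Indeed, for $\eta>0$ consider in $\cB_r(x_0)$ the functions
\[
\phi_-:=(V_-^\mu-U_--\eta)_+,\qquad\phi_+:=(U_+-V_+^\mu-\eta)_+.
\]
The support of $\phi_-$ meets $\{t=0\}$ only in $\{d<0\}$, where $u_->0$. By \eqref{e:EL} and the subsolution property of $V_-^\mu$, we get $E(\phi_-)\le0$. The support of $\phi_+$ meets $\{t=0\}$ only in $\{d>0\}$, because $u_+=0$ where $d\le0$. Hence $E(\phi_+)\le\lambda_+\int_{B_r(x_0)}(\phi_++\eta)\phi_+$. As $\lambda_+$ is small, the trace inequality gives $E(\phi_+)\le C\eta^2$. Letting $\eta\to0$ we obtain \eqref{e:order}.

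We show that $I$ is closed. Let $\mu\in\overline I$. Then \eqref{e:order} holds in $\overline{\cB_r(x_0)}$, so $u_->0$ where $d_\mu<0$. Suppose that $u_-(x_1)=0$ at some $x_1\in\overline{B_r(x_0)}$ with $d_\mu(x_1)=0$. This point is not on $\pa B_r(x_0)$, since there \eqref{e:order} holds also for $\mu-\kappa$, and $V_-^{\mu-\kappa}(x_1,0)>0$. By \eqref{e:order}, $x_1\in Z(\bu)$ and, as $r'\to0^+$,
\[
M_-(x_1,r')\ge(1-\e sp_-+o(1))(r')^s,\qquad M_+(x_1,r')\le(1+\e sp_++o(1))(r')^s.
\]
Since $p_++p_-<0$, this contradicts Corollary \ref{c:visc}.

Therefore $-\kappa\in I$. By \eqref{e:order} and \eqref{e:disp}, $h_{n,\pm}\le g_\pm-\kappa+o(1)$ in $\cB_r(x_0)$. This gives $v^*(x_0)\le\psi(x_0')-\kappa$, a contradiction. The claim is proved.

\smallskip

\emph{Step 4) The limit is harmonic.} We show that $v^*$ is subharmonic in the viscosity sense. If not, there are a closed ball and a smooth $\varphi$ with $\Delta\varphi<0$ in it, such that $v^*-\varphi$ has a strict maximum at the center. For small $\eta>0$, the function $v^*-\varphi+\eta|y|$ attains its maximum at an interior point $x_0$. This point lies on $\{y=0\}$, because elsewhere the function is strictly subharmonic. Then $v^*$ is touched from above at $x_0$ by a function of type \eqref{e:test}, with $p_\pm=\pm\pa_y\varphi(x_0)-\eta/2$. This contradicts Step 3.

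Exchanging the two phases and reflecting $x_N$, we see that $v_*$ is superharmonic. The two functions agree almost everywhere, so the mean value inequalities give $v^*\le v_*$ everywhere. Hence $v^*=v_*$ is a harmonic extension of $v$ to $B_1$. Moreover $h_\pm^*=h_{\pm*}$, that is, $h_{n,\pm}$ converges uniformly in $\cB_{1/2}\cap\{t>0\}$.

\smallskip

\emph{Step 5) Conclusion.} We have $v(0)=0$. Indeed, if $\pm v(0)>0$, the uniform convergence would give $u_\pm(0)>0$ for large $n$. Let $(\nu,p):=\nabla v(0)$, which is bounded by a dimensional constant. By \eqref{e:modes},
\[
|h_\pm-(\nu\cdot x'\pm p\varrho)|\le C_0|X|^2\qquad\text{in }\cB_{1/2},
\]
with $C_0=C_0(N,s)$. Set $e':=(\e\nu,1)/|(\e\nu,1)|$ and $b':=1+\e sp$. By \eqref{e:shift}, dividing $U_\pm$ by $b'$ cancels the term $\e p\varrho$ in the argument of $P$, up to $O(\e^2)$. Thus
\[
\frac{U_\pm}{b'}=P(\pm x\cdot e'+\e w_\pm,t),\qquad|w_\pm|\le C_0\rho^2+o(1)\quad\text{in }\cB_\rho\cap\{t>0\}.
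\]
We fix $\rho$ so that $2C_0\rho^2\le\rho^{1+\alpha}$. The conclusion then holds for large $n$.
\end{proof}

\begin{corollary}\label{c:epsreg}
Let $0<\alpha<\min\{1,2s\}$. There is $\e_2>0$ such that, if $\bU\in\cM_{\e_2}(\cB_1)$ is $\e_2$-flat in $\cB_1$, then $Z(\bu)\cap B_{1/4}$ is a $C^{1,\alpha}$ graph, with Lipschitz constant at most $1$, which separates $\omega_+$ from $\omega_-$. At each of its points the expansion in Theorem \ref{t:fb}-($b$) holds, and the vanishing order is $s$.
\end{corollary}

\begin{proof}
Let $e$ be the direction of flatness. Fix a small $\e\le\e_1$, and let $\e_2\le\min\{\e_1\e/4,\sigma_0\}$. If $x_0\in Z(\bu)\cap B_{1/2}$, then $|x_0\cdot e|\le\e_2$, and so $\bU$ is $\e$-flat in $\cB_{1/2}(x_0)$. By \eqref{e:restr}, and since $\alpha<2s$, Proposition \ref{p:improve} can be iterated at $x_0$. The directions and the coefficients converge geometrically to some $e(x_0)$ and $b(x_0)>0$, with $|e(x_0)-e|\le C\e$. By \eqref{e:shift}, for all $r\le1/2$ the function $\bU$ is $C\e r^\alpha$-flat in $\cB_r(x_0)$, with direction $e(x_0)$ and coefficient $b(x_0)$.

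This gives the expansion. It also shows that, in $B_{1/2}(x_0)$,
\[
u_\pm(x)>0\qquad\text{if }\pm(x-x_0)\cdot e(x_0)>C\e|x-x_0|^{1+\alpha}.
\]
Each line parallel to $e$ through $B_{1/4}$ passes from $\omega_-$ to $\omega_+$, and hence meets $Z(\bu)\cap B_{1/2}$. For small $\e$, the last property implies that it does so exactly once, and that the resulting graph has $C^{1,\alpha}$ norm at most $C\e$.
\end{proof}

\section{Regularity of the nodal set}\label{s:reg}

We first record that regular points are stable under convergence.

\begin{lemma}\label{l:stable}
Let $\bU_n\to\bU$ as in Lemma \ref{l:comp}, and let $x_0\in B_R\setminus\Sigma(\bu)$. There is $r>0$ such that, for large $n$, the set $Z(\bu_n)\cap B_r(x_0)$ is contained in a graph with Lipschitz constant $1$ and does not meet $\Sigma(\bu_n)$.
\end{lemma}

\begin{proof}
If $\bu(x_0)\ne0$, this follows from the uniform convergence. Otherwise $\cO(\bu,x_0)=s$. By Proposition \ref{p:blow} and Lemma \ref{l:lower}, some rescaling of $\bU$ at $x_0$ is as close as we wish to a two-plane solution in $\cB_4$. The same then holds for $\bU_n$ with $n$ large. We apply Lemma \ref{l:start} and Corollary \ref{c:epsreg}.
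\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fb}]
By Lemma \ref{l:belong} and scaling, we may work with $\bU\in\cM_{\sigma_0}(\cB_2)$.

\emph{Step 1) The regular set.} If $\cO(\bu,x_0)=s$, a blow-up sequence at $x_0$ converges to a two-plane solution. By Lemma \ref{l:start}, Corollary \ref{c:epsreg} applies to its elements of large index. This proves ($b$), and shows that $\Sigma(\bu)$ is relatively closed.

\emph{Step 2) The gap.} Suppose that there are minimizing cones $\bU_n$ of degrees $\gamma_n>s$, with $\gamma_n\to s$. By Lemma \ref{l:upper}, after discarding trivial components and passing to a subsequence, they all have the same number $k\le K$ of components. By Lemma \ref{l:comp}, once normalized they subconverge to a minimizing cone of degree $s$. Since $0\in\Sigma(\bu_n)$, this contradicts Lemma \ref{l:stable}. The dichotomy in ($a$) follows from Proposition \ref{p:blow}.

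\emph{Step 3) Dimension of the singular set.} We use Federer's reduction, see \cite[Appendix A]{Si}. Suppose that $\cH^m(\Sigma(\bu))>0$ for some $m>N-2$. At $\cH^m$-almost every point of $\Sigma(\bu)$, the upper density of this set with respect to the content $\cH^m_\infty$ is positive. We blow up at such a point. By Lemma \ref{l:stable}, limits of singular points are singular. Hence we obtain a minimizing cone $\bU_0$ with $\cH^m(\Sigma(\bu_0))>0$.

If $\dim Y(\bU_0)\le N-2$, then $\cH^m(Y(\bU_0))=0$, and we repeat the construction at a point outside $Y(\bU_0)$. This increases $\dim Y$. After finitely many steps we reach a cone with $\dim Y=N-1$ and non-empty singular set, against Lemma \ref{l:lower}.

Let now $N=2$, and suppose that distinct singular points $x_n$ converge to an interior point $x_0$. The blow-up at $x_0$ with radii $|x_n-x_0|$ has a singular point $y\ne0$. A further blow-up at $y$ is invariant along $y$ and has degree larger than $s$. This again contradicts Lemma \ref{l:lower}.

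\emph{Step 4) Measure of the nodal set.} We use a covering argument in the spirit of \cite{HS}. We claim that, if $\sigma_0$ is small and $C$ is large, every $\bU\in\cM_{\sigma_0}(\cB_2)$ admits finitely many balls $B_{r_j}(x_j)$, with $x_j\in\overline{B_1}$ and $r_j\le1/2$, such that
\[
\sum_jr_j^{N-1}\le\frac12,\qquad\cH^{N-1}\Big(Z(\bu)\cap\overline{B_1}\setminus\bigcup_jB_{r_j}(x_j)\Big)\le C.
\]
Otherwise, take a sequence violating the claim with $\sigma_0=1/n$ and $C=n$, and let $\bU$ be a limit given by Lemma \ref{l:comp}. By Step 3, the compact set $\Sigma(\bu)\cap\overline{B_1}$ can be covered by balls as above. The rest of $\overline{B_1}$ is covered by finitely many balls given by Lemma \ref{l:stable}. In these balls the measure of $Z(\bu_n)$ stays bounded, a contradiction.

We apply the claim again in each $\cB_{2r_j}(x_j)$, and so on. The parts of $Z(\bu)$ left uncovered at the various steps have total measure at most $2C$. What remains is covered, for every $m\in\mathbb N$, by balls whose radii satisfy $\sum r^{N-1}\le2^{-m}$, and so it is $\cH^{N-1}$-negligible. Hence $\cH^{N-1}(Z(\bu)\cap B_1)\le2C$.
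\end{proof}

\section{A singular minimizing cone in dimension $N=2$}\label{s:ex}

\begin{proof}[Proof of Proposition \ref{p:sharp}]
It is enough to find a minimizing cone with three non-trivial components when $N=2$. Its degree is then larger than $s$ by Lemma \ref{l:lower}. Its trivial extension to higher dimensions is minimizing, by Fubini's theorem, and is singular along $\{0\}\times\R^{N-2}$.

\emph{Step 1) The boundary data.} Divide $\R^2$ into three open sectors $Q_1,Q_2,Q_3$ of angle $2\pi/3$. Let $p_i\in\pa B_1$ lie on the ray separating the two sectors other than $Q_i$. Set
\[
G_i(X):=|X-p_i|\,\frac{\dist(X,\R^2\setminus Q_i)}{\dist(X,\{p_1,p_2,p_3\})}.
\]
These functions are bounded and segregated. Moreover $|\nabla G_i|\le C/\dist(X,\{p_1,p_2,p_3\})$, so that $G_i\in H^1_a(\cB_1)$ because $a>-1$. If $X\in S_1$, $t>0$ and $x\in\overline{Q_i}$, then $G_i(X)\ge1/2$. By the direct method, \eqref{pbB} has a minimizer $\bU$ with these data.

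Let $p\in\pa B_1\setminus\overline{Q_i}$. Then $G_i(X)\to0$ as $X\to p$. Comparing the subsolution $U_i$ with the solutions $\eta+C_\eta(1-x\cdot p)$, for $\eta>0$, we see that $U_i(X)\to0$ as $X\to p$.

Fix $\e\in(0,1/4)$, and let $X_\e(x):=(x,\e(1-|x|))$ for $x\in B_1$. The sum $\overline U:=U_1+U_2+U_3$ is a non-negative solution in $\{t>0\}$, and it is at least $1/2$ on the hemisphere. We apply the boundary estimate for uniformly elliptic equations near a point of $S_1$ at height $(1-|x|)/2$ and at distance at most $C(1-|x|)$ from $x$. A Harnack chain then gives $\overline U(X_\e(x))\ge c(\e)>0$ for all $x\in B_1$.

\emph{Step 2) A balanced point.} Let $A_i$ be the closure of $\{x\in B_1\ |\ 3U_i\ge\overline U\text{ at }X_\e(x)\}$. These sets cover $\overline{B_1}$, and $A_i\cap\pa B_1\subset\overline{Q_i}$ by Step 1. We regard $\overline{B_1}$ as a triangle with vertices $-p_i$. The Knaster-Kuratowski-Mazurkiewicz lemma gives a point $x_\e\in A_1\cap A_2\cap A_3$. It cannot lie on $\pa B_1$. Hence $U_1=U_2=U_3$ at $X_\e(x_\e)$.

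We rescale at $x_\e$ by the factor $\e(1-|x_\e|)$ and normalize. This gives elements of $\cM_0(\cB_{1/\e})$ whose three components agree at $(0,1)$. By Lemma \ref{l:comp} and \eqref{e:hopf}, as $\e\to0$ they subconverge to an entire minimizer, still denoted by $\bU$, with three non-trivial components.

\emph{Step 3) Blow-down.} By \eqref{e:log}, $M(0,R)=o(R^{2s})$ as $R\to\infty$. By \eqref{e:tail} at scale $R$, no component can then have zero trace. Choose $y_i\in\omega_i$. Proposition \ref{p:clean} gives $M_i(y_i,R)\ge\e_0M(y_i,R)$ for all $R>0$. Hence any limit of $\bU(R\,\cdot)/M(0,R)$ as $R\to\infty$ has three non-trivial components.

The frequency $\cN(0,R)$ is positive and non-decreasing. It is bounded, by the Caccioppoli inequality and \eqref{e:hopf}. The limit therefore has constant positive frequency, and it is the required minimizing cone.
\end{proof}

\end{document}
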